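\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Sharp unconditional uniqueness for Benjamin--Ono]{The sharp threshold for unconditional uniqueness for the Benjamin--Ono equation}
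\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponents $s\ge0$ for which solutions of the Benjamin--Ono equation are unique in $C(\R;H^s)$. On the line and on the torus, this holds if and only if $s>s_*=(11-2\sqrt{30})/4\approx0.0114$. Uniqueness follows from an iterated short-time estimate, a normal form, and a stability bound derived from G\'erard's explicit formula. At $s=s_*$, convex integration produces infinitely many distributional solutions from every smooth datum. In particular, unconditional uniqueness fails in $L^2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real-valued solutions of the Cauchy problem for the Benjamin--Ono equation (BO),
\begin{equation}\label{BO}
\dt u+\cH\dx^2u=\dx(u^2),\qquad u|_{t=0}=u_0 .
\end{equation}
The space variable ranges over $\R$ or $\T=\R/2\pi\Z$, and $\cH$ is the Fourier multiplier with symbol $-i\operatorname{sgn}\xi$. The equation describes long internal waves in a deep stratified fluid \cite{Ben,Ono}.

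Global well-posedness in $H^s$, $s\ge0$, is due to Ionescu and Kenig \cite{IK} on the line and to Molinet \cite{Mol} on the torus; see also \cite{MolP}. These works build on the gauge transformation of Tao \cite{Tao}. Using complete integrability, G\'erard, Kappeler and Topalov \cite{GKT} and Killip, Laurens and Vi\c san \cite{KLV} extended the flow to all $s>-\frac12$. At low regularity, these theorems give uniqueness only among limits of smooth solutions or within an auxiliary space.

The equation itself makes sense as soon as $u(t)\in L^2$. By a \emph{solution} on an interval $I$ we mean a function $u\in C(I;L^2)$ that satisfies \eqref{BO} in the sense of distributions or, equivalently, in Duhamel form. Following Kato \cite{Kato}, we say that \emph{unconditional uniqueness} holds in $H^s$ if a solution in $C(I;H^s)$ is determined by its datum.

For BO this was proved in $H^{1/2}(\R)$ by Burq and Planchon \cite{BP}, for $s>\frac14$ on $\R$ by Molinet and Pilod \cite{MolP}, and for $s>\frac16$ on $\T$ by Kishimoto \cite{Kis}. Mosincat and Pilod \cite{MP} reached $s>3-\sqrt{33/4}\approx0.128$ in both settings, and suggested that every $s>0$ should be attainable. Molinet and Zhu \cite{MZ} recently announced the range $s>\frac1{10}$ on the line, which is the best that we know of. With stronger dispersion, unconditional uniqueness holds in $L^2$: see \cite{Zhou,BIT} for KdV, and \cite{MZ} for the dispersion $|D|^\alpha\dx$ on $\R$ with $\frac{55}{38}<\alpha\le2$.

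We show that the exact threshold for BO is
\[
s_*:=\frac{11-2\sqrt{30}}4=0.011387\ldots,
\]
the smaller root of $(1+4s)^2=96s$. Both of the following theorems hold on $\R$ and on $\T$.

\begin{theorem}\label{thm:uniq}
Let $s>s_*$ and $u_0\in H^s$. Then \eqref{BO} has exactly one solution in $C(\R;H^s)$. Every solution in $C(I;H^s)$, where $I\ni0$ is an interval, is a restriction of it.
\end{theorem}

\begin{theorem}\label{thm:non}
For every $u_0\in H^\infty$, problem \eqref{BO} has infinitely many solutions in $C(\R;H^{s_*})$.
\end{theorem}

Thus, for $s\ge0$, unconditional uniqueness holds in $H^s$ if and only if $s>s_*$. In particular, the expectation expressed in \cite{MP} is false for $0<s\le s_*$.

\begin{remark}
Nonuniqueness for one-dimensional dispersive equations was obtained by Christ \cite{Christ} and, through convex integration, by Gismondi, Ma, Pathak and Radu \cite{GMPR}. Their solutions are too rough for the nonlinearity to be integrable, so the product has to be given a generalized meaning. In Theorem~\ref{thm:non}, $u^2\in C(\R;L^1)$ is the ordinary product.
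\end{remark}

\begin{remark}
The choice $u_0=0$ gives solutions that do not conserve the $L^2$ norm. It also shows that regularity or decay of the datum alone cannot restore uniqueness in $C(\R;H^{s_*})$. Correia \cite{Cor} has a uniqueness statement for all $s>0$ in a weighted setting; we claim no weighted bounds for our solutions at positive times.
\end{remark}

Let us outline the proofs. Suppose that, for each $K$, the part of a solution at frequency $K$ behaves like a free wave on time intervals of length $K^{-1-\gamma}$. The main obstacle to lengthening these intervals is the forcing by two waves of much higher frequency $L$. Its size is $L^{-2s}$, and a normal form gains a further factor $L^\gamma/K$. The worst case is $L=K^{1/\gamma}$, which leads to the recursion
\begin{equation}\label{rec}
\gamma\longmapsto g(\gamma):=\frac{1+4s}3-\frac{8s}{3\gamma}.
\end{equation}
When $s>s_*$ this map has no fixed point, and finitely many steps give $\gamma<4s$. We can then approximate the solution by smooth functions that solve BO up to an error which is small in $L^1_tH^{-1}_x$. Finally, we deduce from G\'erard's explicit formula \cite{Ger} that such an error has little effect on the flow. No gauge transformation is needed.

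Estimates on frequency-dependent time intervals go back to \cite{BGT,KT}. They were applied to uniqueness in \cite{MP} and, in bilinear form, in \cite{MZ}; the starting point of our iteration is essentially the time scale used in \cite{MZ}. Normal forms were used for uniqueness in \cite{BIT,Kis,MP}. For another use of the explicit formula in approximating rough solutions, see \cite{ABL}.

For Theorem~\ref{thm:non} we realize the worst interaction at infinitely many scales. We add a term $\dx R$ to the equation and reduce $R$ step by step, in the manner of De Lellis and Sz\'ekelyhidi \cite{DS}. Each step adds narrow, fast wave packets whose square has time average close to $R$. Intermittency and temporal correctors are borrowed from \cite{BV,BCV}, and the use of a few moving bumps that act through their time average is close to \cite{BCK}. In the present scalar problem a square can only cancel a nonnegative $R$. We keep $R$ nonnegative by letting a positive envelope travel with each packet. The endpoint is reached because \eqref{rec} has a double fixed point at $s=s_*$.

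Sections~\ref{sec:pre}--\ref{sec:proofs} deal with the line. Section~\ref{sec:pre} contains the short-time estimates and the stability bound. Section~\ref{sec:nf} constructs the smooth approximations, and Section~\ref{sec:ci} carries out the convex integration step. The theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:per} gives the changes needed on the torus.

\section{Prerequisites}\label{sec:pre}

\subsection{Notation}
We write $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $\langle f,g\rangle=\int f\bar g\,dx$, $D=-i\dx$ and $\tau_yf=f(\cdot-y)$. The norm of $L^p_x$ is $\|\cdot\|_p$, and the \emph{spectrum} of $f$ is $\supp\hat f$. The projection onto frequencies $\xi\ge0$ is $\Pi$. Elements of $L^2_+=\Pi L^2$ are identified with holomorphic functions on the upper half-plane. We set
\[
\cL=\dt+\cH\dx^2,\qquad\omega(\xi)=\xi|\xi|,\qquad U(t)=e^{-it\omega(D)},
\]
and denote by $\cS_t$ the flow of BO on real-valued $H^\infty$ functions.

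Fix a smooth even $\psi$ supported in $[-2,2]$, with $\psi=1$ on $[-1,1]$. Let $P_{\le K}=\psi(D/K)$ and $Q_K=P_{\le K/64}$. Let $P_1=P_{\le1}$, and $P_K=P_{\le K}-P_{\le K/2}$ for dyadic $K\ge2$. We abbreviate $u_K=P_Ku$ and $u_{\le K}=P_{\le K}u$. In Sections~\ref{sec:pre} and~\ref{sec:nf}, $0<s\le\frac18$ is fixed and $J$ denotes a subinterval of $[0,1]$.

\subsection{Strichartz estimates}

The first lemma is standard. We state it on short intervals so that it remains true on $\T$; compare \cite{BGT,MV}.

\begin{lemma}\label{lem:free}
Let $K\ge1$ and $|J|\le K^{-1}$, and let $f,g\in L^2$ have spectra in $[-2K,2K]$. Then
\begin{equation}\label{str}
\|U(t)f\|_{L^4_JL^\infty_x}\lesssim\|f\|_2 .
\end{equation}
If $|\xi_1|-|\xi_2|\ge K/50$ for all $\xi_1\in\supp\hat f$ and $\xi_2\in\supp\hat g$, then
\begin{equation}\label{bil}
\|U(t)f\,U(t)g\|_{L^2_JL^2_x}\lesssim K^{-\frac12}\|f\|_2\|g\|_2 .
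\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{str} is the Strichartz estimate for the Schr\"odinger equation, applied to $\Pi f$ and $(1-\Pi)f$. For \eqref{bil}, multiply by $\eta(K(t-t_0))$, where $t_0\in J$, $|\eta|\ge1$ on $[-1,1]$ and $\hat\eta\in C_c^\infty$. For fixed $\xi$, the set where $|\xi_1|-|\xi-\xi_1|\ge K/50$ is empty or a half-line. On it, $\xi_1\mapsto\omega(\xi_1)+\omega(\xi-\xi_1)$ has derivative at least $K/25$. Hence only an interval of $\xi_1$ of length $O(1)$ contributes to the space-time Fourier transform at a given point $(\tau,\xi)$. By Cauchy--Schwarz and Plancherel, the square of the left side of \eqref{bil} is at most a constant times $\|f\|_2^2\|g\|_2^2\int K^{-2}|\hat\eta(\tau/K)|^2d\tau$.
\end{proof}

Put $\vartheta=\frac{1+s}2$. For $\Lambda\ge1$ and $f\in C([0,1];L^2)$, define
\[
\|f\|_{Y(\Lambda)}=\sup_t\|f(t)\|_2+\sup_{t\ne t'}\frac{\|U(-t)f(t)-U(-t')f(t')\|_2}{(\Lambda|t-t'|)^\vartheta}.
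\]
This norm is nonincreasing in $\Lambda$, and bounded Fourier multipliers act boundedly on it.

\begin{lemma}\label{lem:Y}
Let $1\le L\le K\le\Lambda$, and let $f_1,f_2,f_3$ have spectra in $[-2K,2K]$. Then, for every $J$,
\begin{equation}\label{strY}
\|f_1\|_{L^4_JL^\infty_x}\lesssim(1+\Lambda|J|)^{\frac14}\|f_1\|_{Y(\Lambda)} .
\end{equation}
If one of the $f_i$ has spectrum in $\{|\xi|\ge K/8\}$, then
\begin{equation}\label{triY}
\|Q_L(f_1f_2f_3)\|_{L^1_JL^1_x}\lesssim|J|^{\frac12}K^{-\frac12}(1+\Lambda|J|)^{\frac12}\prod_{i=1}^3\|f_i\|_{Y(\Lambda)} .
\end{equation}
\end{lemma}

\begin{proof}
By subdividing $J$ we may assume $|J|\le\Lambda^{-1}$. Given $f$, split $J$ into $2^k$ equal intervals, and define $f^{(k)}$ by freezing $U(-t)f(t)$ at the left endpoint of each. Then $f=f^{(0)}+\sum_{k\ge1}(f^{(k)}-f^{(k-1)})$. The $k$th term is a free wave on each of the $2^k$ intervals, and the $\ell^2$ sum of the $L^2$ norms of these waves is $O(2^{k(1/2-\vartheta)}\|f\|_{Y(\Lambda)})$. This is summable in $k$. Hence \eqref{str} and \eqref{bil} hold for general functions, with $Y(\Lambda)$ norms on the right. This proves \eqref{strY}.

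For \eqref{triY}, cut the three spectra into $O(1)$ intervals of length at most $K/200$. A triple of intervals contributes only if it contains frequencies with $|\xi_1+\xi_2+\xi_3|\le K/32\le\mu/4$, where $\mu=\max|\xi_i|\ge K/8$. Then $\min|\xi_i|\le3\mu/4$, since otherwise the sum would have modulus at least $\mu/2$. So two of the intervals are separated as required in \eqref{bil}. Estimate the corresponding product, and the remaining factor, in $L^2_JL^2_x$.
\end{proof}

\subsection{A stability estimate for smooth solutions}

For real $\varphi\in H^\infty$, let $L_\varphi f=Df-\Pi(\varphi f)$ be the Lax operator on $L^2_+$. Let $X^*$ act on $L^2_+$ by $\widehat{X^*f}=i\partial_\xi\hat f$ on $\xi>0$. G\'erard's formula \cite[Theorem~4]{Ger}, in which time runs in the opposite direction to \eqref{BO}, states that for $\operatorname{Im}z>0$,
\begin{equation}\label{explicit}
(\Pi\cS_t\varphi)(z)=\frac1{2\pi i}\,\hat\alpha(0^+),\qquad\alpha=(X^*+2tL_\varphi-z)^{-1}\Pi\varphi\in L^2_+ .
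\end{equation}

\begin{lemma}\label{lem:stab}
Let $B\ge1$ and $z=iy$, with $y$ sufficiently large in terms of $s$ and $B$. If $\varphi_1,\varphi_2\in H^\infty$ are real, $\|\varphi_j\|_{H^s}\le B$ and $0\le t\le1$, then
\[
|(\Pi\cS_t\varphi_1)(z)-(\Pi\cS_t\varphi_2)(z)|\le C(s,B,y)\,\|\varphi_1-\varphi_2\|_{H^{-1}} .
\]
\end{lemma}

\begin{proof}
We may assume $t>0$ and $y\ge1$. Let $\cR=(x+2tD-z)^{-1}$ on $L^2(\R)$. Since $x+2tD=e^{-ix^2/4t}(2tD)e^{ix^2/4t}$, both $\cR$ and $\cR^*$ have norm at most $1/y$ on $L^2$, and norm $O((ty)^{-1/2})$ from $L^2$ to $L^q$ for $2\le q\le\infty$. Moreover,
\[
\widehat{\cR g}(\xi)=i\int_\xi^\infty e^{it(\xi^2-\eta^2)-iz(\xi-\eta)}\hat g(\eta)\,d\eta .
\]
In particular $\cR^*$ preserves $L^2_+$. Let $\alpha_j$ correspond to $\varphi_j$ in \eqref{explicit}, and put $g_j=\Pi\varphi_j+2t\Pi(\varphi_j\alpha_j)$. Solving the differential equation for $\hat\alpha_j$ on $\xi>0$ gives
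\[
\alpha_j=\Pi\cR g_j,\qquad(\Pi\cS_t\varphi_j)(z)=\langle g_j,k\rangle,\qquad\text{where }\hat k=e^{it\xi^2-i\bar z\xi}\,\ind_{\xi>0}.
\]
Taking the jumps at $\xi=0$ into account, we also have
\begin{equation}\label{jumps}
(x+2tD-z)\alpha_j=g_j-\langle g_j,k\rangle,\qquad(x+2tD-\bar z)k=\tfrac i{2\pi}.
\end{equation}
The embedding $H^s\subset L^{2/(1-2s)}$ gives $\|g_j\|_2\le B+CBy^{-1/2}\|g_j\|_2$. So for large $y$,
\begin{equation}\label{alpha}
\|g_j\|_2+\|\alpha_j\|_2+t\|\alpha_j\|_{1/s}\lesssim B .
\end{equation}

Next we solve the adjoint equation $\beta=k+\cK\beta$, where $\cK\beta=2t\cR^*\Pi(\varphi_2\beta)$. We use the norm $\|\beta\|_*=\|(x-\bar z)\beta\|_\infty\ge y\|\beta\|_\infty$. Write $f=\Pi(\varphi_2\beta)=f_0+f_1$ with $f_0=P_{\le1}f$. The commutator of $x$ with $\Pi(1-P_{\le1})$ is bounded on $L^2$, so
\[
y\|f_0\|_{H^1}+\|f\|_2+\|(x-\bar z)f_1\|_2\lesssim B\|\beta\|_* .
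\]
The relations $[D,\cR^*]=i(\cR^*)^2$ and $[x,\cR^*]=-2it(\cR^*)^2$ yield
\[
(x-\bar z)\cR^*f=f_0+\cR^*\big((x-\bar z)f_1-2tDf_0-2it\cR^*f\big).
\]
Estimating this in $L^\infty$ gives $\|\cK\beta\|_*\lesssim By^{-1/2}\|\beta\|_*$. Estimating it in $L^2$, and using $D\cK\beta=f-(x-\bar z)\cR^*f$, gives $\|D\cK\beta\|_2\lesssim B\|\beta\|_*$. By \eqref{jumps}, $\|k\|_*+\|k\|_{H^1}\lesssim1$. Thus, for large $y$, a Neumann series gives a solution $\beta\in L^2_+$ with $\|\beta\|_\infty+\|\beta\|_{H^1}\le C(B,y)$.

Pair the identity
\[
g_1-g_2=\Pi\big((\varphi_1-\varphi_2)(1+2t\alpha_1)\big)+2t\Pi\big(\varphi_2\Pi\cR(g_1-g_2)\big)
\]
with $\beta$. The result is
\[
\langle g_1-g_2,k\rangle=\int(\varphi_1-\varphi_2)(\bar\beta+2t\alpha_1\bar\beta)\,dx .
\]
It remains to bound $2tD(\alpha_1\bar\beta)$ in $L^2$. By \eqref{jumps} and the equation for $\beta$, the terms containing $x$ cancel, and
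\[
2tD(\alpha_1\bar\beta)=\big(g_1-\langle g_1,k\rangle\big)\bar\beta-\alpha_1\overline{\big(\tfrac i{2\pi}+2t\Pi(\varphi_2\beta)\big)} .
\]
The bound follows from \eqref{alpha} and $\|\Pi(\varphi_2\beta)\|_{2/(1-2s)}\lesssim B\|\beta\|_\infty$.
\end{proof}

\section{Normal form reductions}\label{sec:nf}

This section proves the following approximation result. Implicit constants may depend on $s$, on the norm of $u$, and on the exponent $\gamma$ introduced below.

\begin{proposition}\label{prop:approx}
Let $s_*<s\le\frac18$, and let $u\in C([0,1];H^s)$ solve BO. There are real-valued $v_N\in C^1([0,1];H^\infty)$ such that, as $N\to\infty$,
\[
v_N\to u\ \text{ in }C([0,1];H^s),\qquad\cL v_N-\dx(v_N^2)\to0\ \text{ in }L^1([0,1];H^{-1}).
\]
\end{proposition}

For dyadic $K,L$, set
\[
q_L=u_{\le L}^2-u_{\le L/2}^2,\qquad G_K=P_K(u^2-u_{\le K^2}^2)=\sum_{L>K^2}P_Kq_L .
\]
For $\gamma>0$, we say that $(\mathrm H_\gamma)$ holds if, for all dyadic $K\ge1$,
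\begin{align}
\|u_K\|_{Y(K^{1+\gamma})}&\lesssim K^{-s},\label{Ha}\\
\Big\|\int_JG_K\,dt\Big\|_1&\lesssim K^{-2}K^{\frac{3\gamma-1}4-s}\qquad\text{whenever }|J|\le K^{-2}.\label{Hb}
\end{align}
Both bounds are automatic for bounded $K$, so we only need to prove them for $K\ge2^{10}$. By Duhamel's formula and duality, for $J=[t',t]$,
\begin{equation}\label{dual}
\|U(-t)u_K(t)-U(-t')u_K(t')\|_2\lesssim K\sup_f\Big|\int_J\!\int fP_K(u^2)\Big| ,
\end{equation}
where $f$ ranges over free waves of unit $L^2$ norm with spectrum in $\{K/2\le|\xi|\le2K\}$.

\begin{lemma}\label{lem:start}
$(\mathrm H_{\gamma_0})$ holds with $\gamma_0=(1+4s)/3$.
\end{lemma}

\begin{proof}
Here \eqref{Hb} follows from $\|G_K\|_1\lesssim1$. For \eqref{Ha} it suffices to consider $|J|\le K^{-1-\gamma_0}$. By \eqref{str}, the right side of \eqref{dual} is at most a constant times $K|J|^{3/4}=K^{-s}(K^{1+\gamma_0}|J|)^{3/4}$, and $\vartheta\le\frac34$.
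\end{proof}

We record two consequences of $(\mathrm H_\gamma)$. Let $f$ have spectrum in $\{L/8\le|\xi|\le2L\}$, and let $M_1\ge M_2$ with $M_1\gtrsim L$. Then \eqref{triY} and \eqref{Ha} give, uniformly in $y$,
\begin{equation}\label{tri}
\|Q_L(f\,\tau_y(u_{M_1}u_{M_2}))\|_{L^1_JL^1_x}\lesssim\big(|J|^{\frac12}M_1^{-\frac12}+|J|M_1^{\frac\gamma2}\big)(M_1M_2)^{-s}\|f\|_{Y(L^{1+\gamma})}.
\end{equation}
Next, if $J\subset J^*\subset[0,1]$ and $|J^*|\ge K^{-2}$, then \eqref{Hb} implies, for any $f\in C^1([0,1];L^\infty)$,
\begin{equation}\label{avg}
\Big\|\int_Jf\,\tau_yG_K\,dt\Big\|_1\lesssim K^{\frac{3\gamma-1}4-s}\int_{J^*}\big(\|f\|_\infty+K^{-2}\|\dt f\|_\infty\big)\,dt .
\end{equation}
To see this, partition $J^*$ into intervals $I$ of length between $K^{-2}/2$ and $K^{-2}$. Integrate by parts in time on each $I\cap J$, and use $\sup_I\|f\|_\infty\lesssim\int_I(K^2\|f\|_\infty+\|\dt f\|_\infty)$.

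\subsection{First step: two high frequencies producing a low one}

Let $\cB_\beta$ be the bilinear multiplier with symbol $\beta(\xi_1,\xi_2)$, normalized so that $\cB_1(f,g)=fg$. Write $\xi=\xi_1+\xi_2$ and $\Omega=\omega(\xi)-\omega(\xi_1)-\omega(\xi_2)$. If $\beta$ and $\mathfrak m$ are bounded with compact support and $\Omega\beta=\xi\mathfrak m$, the equation gives
\begin{equation}\label{nf}
\cL\cB_\beta(u,u)=\dx\cB_{\mathfrak m}(u,u)+\cB_\beta(\dx(u^2),u)+\cB_\beta(u,\dx(u^2)).
\end{equation}

Let $L\ge2^{10}$. Comparing spectra, we see that
\[
Q_Lq_L=Q_L\big(u_L(u_L+2u_{L/2}+2u_{L/4})\big)=:\cB_{\mathfrak m_L}(u,u).
\]
On the support of $\mathfrak m_L$ we have $L/8\le|\xi_i|\le2L$ and $|\xi|\le L/32$. So $\xi_1\xi_2<0$ and $\Omega=-\xi(\Sigma-|\xi|)$, where $\Sigma=|\xi_1|+|\xi_2|$. Take $\beta=-\mathfrak m_L/(\Sigma-|\xi|)$, put $\cN_L=\cB_\beta(u,u)$, and write \eqref{nf} as
\begin{equation}\label{law}
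\cL\cN_L=\dx Q_Lq_L+F_L .
\end{equation}
We have $(\Sigma-|\xi|)^{-1}=(\Sigma+|\xi|)/(\Sigma^2-\xi^2)$, and $|\xi|\psi(\xi)$ is the Fourier transform of an integrable function. Hence, on the support of $\mathfrak m_L$, the functions $L/(\Sigma-|\xi|)$ and $\xi_i/(\Sigma-|\xi|)$ agree with Fourier transforms of measures on $\R^2$. By scaling, these measures have mass $O(1)$. It follows that
\begin{equation}\label{trivial}
\|Q_Lq_L\|_1+L\|\cN_L\|_1\lesssim L^{-2s},
\end{equation}
and that $F_L$ is a superposition, with total mass $O(1)$, of terms
\begin{equation}\label{model}
Q_L\big(f\,\tau_yP_{L''}(u^2)\big),\qquad f=\tau_{y'}u_{L'},\qquad L',L''\in\{L,L/2,L/4\}.
\end{equation}

\begin{lemma}\label{lem:flux}
Assume $(\mathrm H_\gamma)$.

\textup{(i)} If $L^{-1}\le h\le1$ and $|J|\le h$, then $\|\int_JF_L\,dt\|_1\lesssim hL^{\gamma-2s}$.

\textup{(ii)} If $\gamma<4s$, then $\int_0^1\|F_L\|_1\,dt\lesssim L^{\frac\gamma2-2s}$.
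\end{lemma}

\begin{proof}
It suffices to treat \eqref{model}. For $M_1\ge M_2$, the term $P_{L''}(u_{M_1}u_{M_2})$ vanishes unless $M_1\sim L$ or $M_1\sim M_2\gtrsim L$. Write $P_{L''}$ as an average of translations and apply \eqref{tri}. The terms with $M_1\le M_*$ then contribute at most a constant times
\[
hL^{-s}\Big(L^{\frac\gamma2-s}+\sum_{L\le M\le M_*}M^{\frac\gamma2-2s}\Big)
\]
to the $L^1_JL^1_x$ norm. Taking $M_*=\infty$ and $h=1$ proves (ii).

For (i), take $M_*=(L'')^2$. The last display is then $O(hL^{\gamma-2s})$, and the remaining term is $Q_L(f\,\tau_yG_{L''})$. By the equation and Bernstein's inequality, $\|\dt f\|_\infty\lesssim L^2(\|f\|_\infty+1)$. Choose $J^*\supset J$ of length $h$. By \eqref{avg} and \eqref{strY}, this term contributes at most a constant times
\[
L^{\frac{3\gamma-1}4-s}\,h\,\big(1+L^{\frac{1+\gamma}4-s}\big)\lesssim hL^{\gamma-2s}.\qedhere
\]
\end{proof}

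\subsection{Second step: lengthening the time scale}

\begin{lemma}\label{lem:iter}
If $\gamma\ge4s$ and $(\mathrm H_\gamma)$ holds, then $(\mathrm H_{\gamma'})$ holds with $\gamma'=\max\{\gamma-2s,\,g(\gamma)\}$, where $g$ is defined in \eqref{rec}.
\end{lemma}

\begin{proof}
Let $K\ge2^{10}$, $L>K^2$ and $|J|\le K^{-2}$. Then $P_KQ_L=P_K$. Apply $\dx^{-1}P_K$ to \eqref{law} and integrate over $J$. By \eqref{trivial} and Lemma~\ref{lem:flux}(i) with $h=K^{-2}$,
\[
\Big\|\int_JP_Kq_L\,dt\Big\|_1\lesssim K^{-1}\big(L^{-1-2s}+K^{-2}L^{\gamma-2s}\big)\lesssim K^{-3}L^{\gamma-2s}.
\]
By \eqref{trivial}, the left side is also $O(K^{-2}L^{-2s})$. Since $\gamma>2s$,
\[
\Big\|\int_JG_K\,dt\Big\|_1\lesssim K^{-2}\sum_LL^{-2s}\min\{1,L^\gamma/K\}\lesssim K^{-2-\frac{2s}\gamma}.
\]
As $\frac{3g(\gamma)-1}4-s=-\frac{2s}\gamma$, this proves \eqref{Hb} for $\gamma'$.

For \eqref{Ha}, let $h=|J|\le K^{-1-\gamma'}$. We must bound the right side of \eqref{dual} by $K^{-s}(K^{1+\gamma'}h)^\vartheta$. Split $P_K(u^2)=P_K(u_{\le K^2}^2)+G_K$.

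In the first part, move $P_K$ onto $f$ and expand in frequencies $M_2\le M_1\le K^2$. Again $M_1\sim K$ or $M_1\sim M_2\gtrsim K$. Each term can be estimated by \eqref{tri}, since $Q_K$ preserves integrals, or by Bernstein's inequality for $u_{M_2}$. Its contribution to \eqref{dual} is therefore at most a constant times
\[
\Big(\min\big\{(Kh)^{\frac12},\,KhM_2^{\frac12}\big\}+KhM_1^{\frac\gamma2}\Big)(M_1M_2)^{-s}.
\]
The minimum is at most $(Kh)^\vartheta M_2^{s/2}$. Summing, and using $\gamma\ge4s$, we obtain
\[
K^{-s}(Kh)^\vartheta+Kh\big(K^{\frac\gamma2-s}+K^{\gamma-4s}\log K\big)\lesssim K^{-s}\big((Kh)^\vartheta+K^{1+\gamma-2s}h\big).
\]
This is acceptable because $\gamma'\ge\gamma-2s$.

Now consider $G_K$. If $h\ge K^{-2}$, we use \eqref{avg} with the exponent $\gamma'$, which is already available. Together with $\|\dt f\|_\infty\lesssim K^2\|f\|_\infty$ and \eqref{str}, it gives the bound
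\[
K\cdot K^{\frac{3\gamma'-1}4-s}h^{\frac34}=K^{-s}(K^{1+\gamma'}h)^{\frac34}.
\]
If $h\le K^{-2}$, we use $\|f\|_\infty\lesssim K^{1/2}$ and the bound $\|G_K\|_1\lesssim K^{-4s}$ from \eqref{trivial}. This gives $hK^{3/2-4s}\le K^{-s}(Kh)^\vartheta$. Both bounds are acceptable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
For every $\gamma>0$,
\[
\gamma-g(\gamma)\ge2\sqrt{8s/3}-\frac{1+4s}3>0,
\]
because $96s>(1+4s)^2$. Thus Lemma~\ref{lem:start} and finitely many applications of Lemma~\ref{lem:iter} give $(\mathrm H_\gamma)$ for some $\gamma<4s$.

Let $N$ be a large dyadic number, and let $N_*\ge N^{1/s}$ be dyadic. Then
\[
P_{\le N}(u^2)-u_{\le N}^2=\cB_{\mathfrak m}(u,u)+\sum_{N<L\le N_*}P_{\le N}Q_Lq_L+P_{\le N}(u^2-u_{\le N_*}^2),
\]
where $\mathfrak m$ is the symmetric symbol of
\[
(P_{\le N}-1)(u_{\le N}^2)+\sum_{N<L\le128N}P_{\le N}(1-Q_L)q_L .
\]
This symbol is supported where $|\xi|\ge N/32$ and $|\xi_i|\le256N$. It has gradient $O(N^{-1})$, and it vanishes when $\xi_1\xi_2=0$. Hence $|\mathfrak m|\lesssim\min(|\xi_1|,|\xi_2|)/N$. Since
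\[
|\Omega|=\frac{2|\xi\xi_1\xi_2|}{\max(|\xi|,|\xi_1|,|\xi_2|)},
\]
the symbol $\beta=\xi\mathfrak m/\Omega$, taken to be zero where $\Omega=0$, is $O(N^{-1})$. Define
\[
v_N=u_{\le N}-\cB_\beta(u,u)-\sum_{N<L\le N_*}P_{\le N}\cN_L .
\]
All the symbols are real, even and compactly supported, so $v_N$ is real and belongs to $C^1([0,1];H^\infty)$. The Fourier transform of $v_N-u_{\le N}$ is $O(N^{-1})$ and is supported in $|\xi|\lesssim N$. Therefore $v_N\to u$ in $C([0,1];H^s)$, and
\[
\|v_N-u_{\le N}\|_2\lesssim N^{-\frac12},\qquad\|v_N+u_{\le N}\|_\infty\lesssim N^{\frac12-s}.
\]
By \eqref{nf} and \eqref{law}, $\cL v_N-\dx(v_N^2)$ equals
\[
\dx(u_{\le N}^2-v_N^2)-2\cB_\beta(u,\dx(u^2))-\sum_{N<L\le N_*}P_{\le N}F_L+\dx P_{\le N}(u^2-u_{\le N_*}^2).
\]
The first term is $O(N^{-s})$ in $H^{-1}$. So is the second, because its Fourier transform is supported in $|\xi|\sim N$ and bounded by a constant times $\|u^2\|_1\int_{|\xi_1|\lesssim N}|\hat u|\lesssim N^{1/2-s}$. The third is $O(N^{\gamma/2-2s})$ in $L^1_tL^1_x\subset L^1_tH^{-1}_x$, by Lemma~\ref{lem:flux}(ii). The last is $O(N^{1/2}N_*^{-s})=O(N^{-1/2})$ in $H^{-1}$.
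\end{proof}

\section{Convex integration}\label{sec:ci}

Fix $0<T\le1$. We consider pairs $(u,R)$ that solve
\begin{equation}\label{relaxed}
\cL u=\dx(u^2+R)\qquad\text{on }(0,T)\times\R .
\end{equation}
The polynomial $q(y)=2s_*y^2-(s_*+\frac14)y+\frac34$ has the double root $b=3+\frac12\sqrt{30}=5.7386\ldots$, and $q(2)>\frac14$. For a large number $A$ and $n\ge0$, set
\[
m_n=A^{2^n/10^6},\qquad N_n=\big\lceil A^{b^n}m_n^{-44}\big\rceil,\qquad\delta_n=N_{n+1}^{-2s_*}m_n^{-4}.
\]
When $n$ is fixed, we write
\[
m=m_n,\quad N=N_n,\quad K=N_{n+1},\quad\delta=\delta_n,\quad\delta'=\delta_{n+1},\quad\ell=(NK)^{-\frac12}.
\]
Note that $m_{n+1}=m^2$ and $2s_*b=0.13069\ldots$. For large $A$ and all $n$,
\begin{equation}\label{sizes}
\begin{gathered}
(\log N)^2\le m\le N^{0.001},\qquad N^{5.7}\le K\le N^{5.8},\\
N^{-0.131}\le\delta\le N^{-0.13},\qquad N^{-0.76}\le\delta'\le N^{-0.74}.
\end{gathered}
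\end{equation}
With $x_n=\log N_n$, we also have
\begin{align*}
\log\frac{N\sqrt{\delta\ell}}{\delta'}&=2s_*x_{n+2}-(s_*+\tfrac14)x_{n+1}+\tfrac34x_n+6\log m\\
&=(6-44q(2))\log m+O(1).
\end{align*}
Hence, for large $A$,
\begin{equation}\label{key}
N\sqrt{\delta\ell}\le m^{-4}\delta' .
\end{equation}
This is the inequality that determines $s_*$.

Let $\varpi(x)=(1+x^2)^{-1}$ and $h(t,x)=\frac1{10}\delta_0\,t\,\varpi(x)$. A real solution $(u,R)$ of \eqref{relaxed} is \emph{admissible at level $n$} if $u,R\in C^1([0,T]\times\R)$, $u\in C([0,T];H^1)$, and the following hold:
\begin{itemize}
\item[(A1)] $|u|+N^{-1}|\dx u|+N^{-2}|\dt u|\le N$.
\item[(A2)] $|\dx R|\le NR$ and $|\dt R|\le N^2R+1$.
\item[(A3)] $m^{-1}\min(h,N^{-1/2})\le\min(R,N^{-1/2})\le m\min(h,N^{-1/2})$.
\item[(A4)] For each $t$ there is a nonempty set $Z(t)$ with at most $m$ points such that
\[
R(t,x)\le\frac{\delta}{N^{-1}+\dist(x,Z(t))}.
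\]
\end{itemize}
In particular $0\le R\le N\delta$ and $R(0,\cdot)=0$. The inequalities in (A3) remain true if $N^{-1/2}$ is replaced by a smaller positive number.

\begin{proposition}\label{prop:step}
Let $A$ be sufficiently large, and let $(u,R)$ be admissible at level $n$. There is a pair $(u+v,R')$, admissible at level $n+1$, such that $v(0)=0$ and
\begin{equation}\label{vbound}
\sup_t\|v(t)\|_{H^\sigma}\lesssim mK^\sigma\sqrt\delta,\qquad0\le\sigma\le1.
\end{equation}
If $R(T,0)\ge\delta/m$, then also $\sup_t\|v(t)\|_2\gtrsim\sqrt{\delta/m}$.
\end{proposition}

All implicit constants in this section are independent of $A$, $n$, $T$ and $(u,R)$.

\subsection{The amplitudes}

Put $r=(m^{-2}\delta')^2$, $\eps=m^{-3}\delta'$ and $\zeta=N^2\ell\delta$. By \eqref{sizes} and \eqref{key},
\begin{equation}\label{par}
N^{-1.6}\le r\le N^{-\frac12},\qquad N\sqrt{\delta\ell}\le\frac\eps m,\qquad\zeta\le\frac r{m^4},\qquad\frac1{K\ell}=N\ell\le N^{-2}.
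\end{equation}
Extend $R$ by zero to $t<0$. Let $\rho$ be its convolution with a fixed nonnegative mollifier, rescaled to have support in $\{0\le t\le N^{-3},\ |x|\le N^{-2}\}$. By (A2), $R+N^{-2}$ varies by a bounded factor on rectangles of size $N^{-2}\times N^{-1}$. Consequently,
\begin{equation}\label{moll}
|\rho-R|\lesssim N^{-1}(R+N^{-2}),\qquad|\dx^a\dt^c\rho|\lesssim N^{2a+3c-1}(R+N^{-2})\quad(a+c\ge1).
\end{equation}

Let $\lambda_j=2^jr$, where $j\ge0$ runs over the $O(\log N)$ indices with $\lambda_j\le4N\delta$. Let $d_j$ be the largest element of $2\pi\cdot2^\Z$ that does not exceed $\delta/\lambda_j$. We shall use that
\begin{equation}\label{dj}
d_j\gtrsim N^{-1},\qquad m\eps+\min(\lambda_j,\delta)\lesssim\lambda_jd_j\le\delta .
\end{equation}
Choose $\chi\in C_c^\infty(\frac12,2)$ with $\sum_{j\in\Z}\chi(2^{-j}y)^2=1$ for $y>0$. Choose $\tilde\chi\in C_c^\infty(\frac14,4)$ with $0\le\tilde\chi\le1$ and $\tilde\chi=1$ on $[\frac12,2]$. Define
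\[
e_j=\eps\tilde\chi(\rho/\lambda_j),\qquad\bar e=\sum_j\frac{e_j}{d_j},\qquad a_j=\chi(\rho/\lambda_j)\,d_j^{\frac12}\Big((1-N^{-\frac34})\rho-\frac r4-\bar e\Big)^{\frac12}.
\]
By \eqref{dj}, $\bar e\lesssim\rho/m$. So the expression under the last root is at least $\rho/4$ on the support of $\chi(\rho/\lambda_j)$. Each of $a_j/\sqrt\delta$, $a_j^2/\delta$ and $e_j/\eps$ is therefore a smooth function of $\rho/\lambda_j$, with uniform bounds. By \eqref{moll}, each such function $f$ satisfies
\begin{equation}\label{amp}
|f|\lesssim1,\qquad|\dx^a\dt^cf|\lesssim N^{2a+3c-1}\quad(a+c\ge1).
\end{equation}

The part of $R$ that this step leaves untouched is
\[
S:=R-\sum_j\frac{a_j^2+e_j}{d_j}=(R-\rho)+(1-\chi_*)(\rho-\bar e)+\chi_*\Big(N^{-\frac34}\rho+\frac r4\Big),
\]
where $\chi_*=\sum_j\chi(\rho/\lambda_j)^2$. We have $S=R$ where $\rho\le r/4$, and $\chi_*=1$ where $\rho\ge r$. Hence \eqref{moll} and (A2) give
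\begin{equation}\label{S}
S\sim\min(R,r)+N^{-\frac34}R,\qquad|\dx S|\lesssim N^2S,\qquad|\dt S|\le1+CN^3S .
\end{equation}

The following bounds will control nonlocal terms. Let $p_d(x)=d/(\pi(d^2+x^2))$ be the Poisson kernel, let $\nu=\min(h/r,1)$, and let $\ind$ be the indicator of $\{\rho\ge r/8\}$. From now on, convolutions are in $x$ only. Since $\varpi=\pi p_1$, we have $p_d*\nu\lesssim\nu$ for $0<d\le1$. By (A3) and \eqref{moll},
\begin{equation}\label{nu}
m^{-1}r\nu\le\min(R,r)\le mr\nu,\qquad\ind+p_d*\ind\lesssim m\nu\quad(0<d\le1).
\end{equation}

\subsection{The perturbation}

Consider the moving lattices
\[
\Gamma_j(t)=d_j\Z+4j\ell+2Kt .
\]
Every $d_j$ is a multiple of the smallest one, which is much larger than $\ell\log N$. So the lattices are disjoint, and their points are at least $4\ell$ apart.

Let $\cY(t)$ be the set of those $y\in\Gamma_j(t)$, for any $j$, such that $\lambda_j/4\le\rho(t,y)\le4\lambda_j$. By (A4), such a point lies within distance $O(\delta/\lambda_j)$ of $Z(t)$. Hence there are $O(m)$ of them for each $j$, and
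\begin{equation}\label{count}
\#\cY(t)\lesssim m\log N .
\end{equation}

Fix a real $\phi\in C_c^\infty(-1,1)$ with $\int\phi^2=1$, and let $\phi_\ell=\ell^{-1/2}\phi(\cdot/\ell)$. The profile of the wave packets and the accompanying envelope are
\[
W=\sum_j\sum_{y\in\Gamma_j(t)}a_j(t,y)\,\phi_\ell(x-y),\qquad E=\sum_j\sum_{y\in\Gamma_j(t)}e_j(t,y)\,p_\ell(x-y).
\]
Let $B=\sum_{y\in\cY(t)}p_\ell(x-y)$, and let $B_0$ be the part of this sum where $y\in\Gamma_j(t)$ and $(t,y)\in\supp a_j$. Since $\ind=1$ on the disjoint intervals $[y-\ell,y+\ell]$, $y\in\cY(t)$, we have
\begin{equation}\label{B}
\eps B_0\le E\le\eps B,\qquad B\lesssim\ell^{-1}p_\ell*\ind\lesssim\ell^{-1}m\nu .
\end{equation}

We measure errors pointwise by
\[
[F]=|F|+K^{-1}|\dx F|+K^{-2}|\dt F| ,
\]
which satisfies $[FG]\le[F][G]$. Up to a constant factor, $\dt$ may be replaced in this definition by $X=\dt+2K\dx$. In sums such as $W$ and $E$, the operator $X$ acts only on the amplitudes.

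We call $F$ \emph{negligible} if $[F]\lesssim m^{-1}(S+E)$. By \eqref{par}, \eqref{S}, \eqref{nu} and \eqref{B}, a sufficient condition is
\begin{equation}\label{crit}
[F]\lesssim N\sqrt{\delta\ell}\,B_0+N\ell E+\zeta m(\log N)\,\nu .
\end{equation}
Since $|\dx E|\le E/\ell$ and $|XE|\lesssim KN\eps B$, the same bounds give
\begin{equation}\label{E}
K^{-1}|\dx E|+K^{-2}|\dt E|\lesssim N\ell E+\zeta m\nu\lesssim m^{-1}(S+E).
\end{equation}

The oscillating part of the perturbation is $w=\dx\Phi_1$, where
\[
\Phi_1=\operatorname{Im}\Big(\frac{\sqrt2}KWe^{i\theta}+\frac1{2K^2}W^2e^{2i\theta}\Big),\qquad\theta=Kx-K^2t .
\]
Put $V=\sqrt{\delta/\ell}\ge1$.

\begin{lemma}\label{lem:w}
We have $[w]\lesssim V$ and $[w-\sqrt2W\cos\theta]\lesssim1$. The function $\cL\Phi_1-2uw-w^2+W^2$ is negligible.
\end{lemma}

\begin{proof}
On $\supp W$ we have $B_0\gtrsim\ell^{-1}$. By \eqref{crit}, a function supported there is negligible if $[F]\lesssim NV$. From \eqref{amp} and (A1),
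\[
[\dx^aW]\lesssim V\ell^{-a},\qquad[XW]\lesssim KNV,\qquad[e^{i\theta}]\lesssim1,\qquad[u]\le N .
\]
Hence $[w-\sqrt2W\cos\theta]\lesssim V/(K\ell)+V^2/K\lesssim1$ and $[w]\lesssim V$. It follows that $uw$ and $w^2-W^2-W^2\cos2\theta$ are negligible.

The operator $\cL$ commutes with $\operatorname{Im}$, and $\cL=\dt-i\dx^2+2i(1-\Pi)\dx^2$. We compute
\begin{align*}
(\dt-i\dx^2)(We^{i\theta})&=(XW-i\dx^2W)e^{i\theta},\\
(\dt-i\dx^2)(W^2e^{2i\theta})&=\big(2iK^2W^2+(X+2K\dx-i\dx^2)W^2\big)e^{2i\theta}.
\end{align*}
The term $2iK^2W^2$ contributes exactly $W^2\cos2\theta$ to $\cL\Phi_1$. The other terms contribute a function with
\[
[\,\cdot\,]\lesssim NV+\frac V{K\ell^2}+\frac{V^2}{K\ell}\lesssim NV .
\]

It remains to treat the negative frequencies. For $k\in\{1,2\}$ and $a\in\{2,3\}$, the function $(1-\Pi)\dx^a(\phi^k(x/\ell)e^{ikKx})$ has Fourier transform
\[
\ind_{\xi<0}\,(i\xi)^a\,\ell\,\widehat{\phi^k}(\ell(\xi-kK)).
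\]
This is $O(K^{-100})$ in $W^{2,1}$, because $K\ell\ge K^{2/5}$. So the function is $O(K^{-100}(1+x^2)^{-1})$. Each packet in $W^ke^{ik\theta}$ is a translate of $\phi^k(x/\ell)e^{ikKx}$ moving at speed $2K$, times a coefficient $c(t)$ with $[c]\lesssim K$. The contribution of $(1-\Pi)\dx^2$ therefore satisfies $[\,\cdot\,]\lesssim K^{-90}B_0$, and is negligible.
\end{proof}

The second part of the perturbation replaces $W^2+E$ by its average $R-S$. Let $\Delta_j$ be the counting measure of $\Gamma_j(t)$. Let $\sigma_j$ be the mean-zero sawtooth function with
\[
\dx\sigma_j=\Delta_j-d_j^{-1},\qquad X\sigma_j=0,\qquad|\sigma_j|\le\tfrac12 .
\]
Define $z=\dx\Phi_2$, where
\[
\Phi_2=-\frac1{2K}\sum_j\big(\phi_\ell^2*(a_j^2\sigma_j)+p_\ell*(e_j\sigma_j)\big).
\]
The amplitudes have compact support by \eqref{nu}. In the coordinates $(t,x-2Kt)$ one sees that $\Phi_2$ is a smooth function of $t$ with values in $H^\infty$.

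\begin{lemma}\label{lem:z}
The functions $\dt\Phi_2-(W^2+E-R+S)$, $\cH\dx z$ and $\ell^{-1}z$ are negligible. Moreover $[z]\lesssim1$ and $\|[z]\|_2\lesssim\sqrt\delta$.
\end{lemma}

\begin{proof}
Let $(k,f_j)$ stand for $(\phi_\ell^2,a_j^2)$ or $(p_\ell,e_j)$, and put $\bar f=\sum_jf_j/d_j$. In both cases $\int k=1$, $|k|\lesssim p_\ell$, and
\[
|\dx^ak|+|\cH\dx^ak|\lesssim\ell^{-a}p_\ell\qquad(a\ge1).
\]
The supports of the $f_j$ have bounded overlap. By \eqref{dj} and \eqref{amp},
\begin{equation}\label{fbar}
|\bar f|+N^{-1}|\dx\bar f|+N^{-2}|\dt\bar f|\lesssim N\delta\,\ind .
\end{equation}

The corresponding part of $\dt\Phi_2$ is
\[
\Big(\sum_jk*(f_j\Delta_j)-\bar f\Big)+(\bar f-k*\bar f)-\frac1{2K}\sum_jk*(\sigma_j\dt f_j).
\]
Since the packets are disjoint, the first brackets of the two cases add up to $W^2+E-(R-S)$. The last term satisfies $[\,\cdot\,]\lesssim K^{-1}N^2\delta\,p_\ell*\ind\lesssim\zeta m\nu$. By \eqref{fbar}, the two derivative terms in $[\bar f-k*\bar f]$ are also $O(\zeta m\nu)$. For the undifferentiated term, we use
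\begin{gather*}
|\bar f(x)-\bar f(x-y)|\lesssim N\delta\min(1,N|y|)\big(\ind(x)+\ind(x-y)\big),\\
p_\ell(y)\min(1,N|y|)\lesssim N\ell\sum_{\substack{d\in2^\Z\\\ell\le d\le1/N}}p_d(y).
\end{gather*}
With \eqref{nu}, these give $|\bar f-k*\bar f|\lesssim\zeta m(\log N)\nu$. This proves the first claim.

The corresponding part of $z$ is
\[
-\frac1{2K}\,k*\Big(\sum_jf_j\Delta_j-\bar f+\sum_j\sigma_j\dx f_j\Big).
\]
Using the bounds on $k$, together with \eqref{amp} and \eqref{fbar}, we obtain
\[
[\cH\dx z]+\ell^{-1}[z]\lesssim\frac1{K\ell}\Big(\delta B_0+E+\frac{N\delta}KB+N\delta\,p_\ell*\ind\Big).
\]
The term with $B$ accounts for $X$ falling on $f_j$ in the first sum. By \eqref{par} and \eqref{B}, the right side satisfies \eqref{crit}. The same display gives $[z]\lesssim N\ell\delta\,p_\ell*\ind\le1$. Finally, (A4) implies $\|\ind\|_2^2\lesssim m\delta/r\le N^2$, which yields the $L^2$ bound.
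\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Set
\[
v=w+z,\qquad R'=R+\cL(\Phi_1+\Phi_2)-2uv-v^2 .
\]
Then $(u+v,R')$ solves \eqref{relaxed} and has the required regularity. Also $v(0)=0$, since $\rho(0,\cdot)=0$. As $[2u+2w+z]\lesssim N+V\lesssim\ell^{-1}$, the product $(2u+2w+z)z$ is negligible. Lemmas~\ref{lem:w} and~\ref{lem:z} now give
\begin{equation}\label{Rnew}
[R'-S-E]\lesssim m^{-1}(S+E).
\end{equation}
In particular $R'\sim S+E$. We check the four conditions at level $n+1$.

(A1) holds because $[u+v]\lesssim N+V\ll K$.

For (A2), combine \eqref{S}, \eqref{E} and \eqref{Rnew}. They give $|\dx R'|\le Cm^{-1}KR'$ and $|\dt R'|\le1+Cm^{-1}K^2R'$.

For (A3), \eqref{S} and \eqref{nu} give $m^{-1}r\nu\lesssim\min(S,r)\lesssim mr\nu$. We claim that also $\min(E,r)\lesssim mr\nu$. For $y\in\cY(t)$ we have $m\nu\gtrsim1$ on $[y-1,y+1]$, since $\nu$ varies by a bounded factor there. This proves the claim within distance $1$ of $\cY(t)$. At any other point,
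\[
p_\ell(x-y)\lesssim\ell\,p_1(x-y)\lesssim\ell m\,(p_1*\nu)(x)\lesssim\ell m\nu(x).
\]
So $E\lesssim\eps\ell\,\#\cY(t)\,m\nu\lesssim mr\nu$ there, and the claim follows. We have shown that
\[
m^{-1}\min(h,r)\lesssim\min(R',r)\lesssim m\min(h,r).
\]
Since $m_{n+1}=m^2$ and $K^{-1/2}\le r$, this implies (A3).

For (A4), take $Z'(t)=Z(t)\cup\cY(t)\cup\{0\}$. By \eqref{count}, it has at most $m^2$ points. The separation of the points of $\cY(t)$, the old condition (A4), and \eqref{nu} give respectively
\begin{gather*}
E\lesssim\frac\eps{\ell+\dist(x,\cY(t))},\qquad N^{-\frac34}R\le\frac{m^{-1}\delta'}{N^{-1}+\dist(x,Z(t))},\\
\min(R,r)\le m\sqrt{r\varpi}\lesssim\frac{m^{-1}\delta'}{1+|x|}.
\end{gather*}
Thus $R'\lesssim m^{-1}\delta'/(K^{-1}+\dist(x,Z'(t)))$, which implies (A4).

By \eqref{count} and the two lemmas, $\|[v]\|_2\lesssim(\delta m\log N)^{1/2}\le m\sqrt\delta$. This gives \eqref{vbound} by interpolation.

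Finally, suppose $R(T,0)\ge\delta/m$. Choose $j$ with $\chi(\rho(T,0)/\lambda_j)^2\ge\frac12$. By \eqref{dj}, $a_j(T,0)^2\gtrsim\delta/m$ and $d_j\lesssim m$. There is a time $t\le T$ with $T-t\lesssim m/K$ and $0\in\Gamma_j(t)$. By \eqref{amp} we still have $a_j(t,0)^2\gtrsim\delta/m$; in particular $t>0$. On $[-\ell,\ell]$,
\[
v(t)=\sqrt2\,a_j(t,0)\phi_\ell\cos\theta+O(1).
\]
Since $K\ell\gg1$ and $\ell\ll\delta/m$, we conclude that $\|v(t)\|_2\gtrsim\sqrt{\delta/m}$.
\end{proof}

\section{Proof of Theorems~\ref{thm:uniq} and~\ref{thm:non}}\label{sec:proofs}

We use the existence theorem of \cite{IK,Mol,MolP}: on $\R$ and on $\T$, every real datum in $H^s$, $s\ge0$, gives rise to a solution in $C(\R;H^s)$. In particular, a solution in $C([0,T];H^s)$ can be continued to all of $\R$.

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
Only uniqueness needs proof, so we may lower $s$ and assume $s_*<s\le\frac18$. By continuation, time translation and the symmetry $(t,x)\mapsto(-t,-x)$, it suffices to compare two solutions $u,\tilde u\in C([0,1];H^s)$ with the same datum. Let $v_N,\tilde v_N$ be their approximations from Proposition~\ref{prop:approx}, and let $e_N=\cL v_N-\dx(v_N^2)$. Define $\tilde e_N$ likewise. Choose $B$ so that all the $v_N(t)$ and $\tilde v_N(t)$ have $H^s$ norm at most $B-1$.

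Let $\lambda(f)=(\Pi f)(iy)$, with $y$ as in Lemma~\ref{lem:stab}. Fix $t_1\in(0,1]$, and consider the continuous function $\Psi(t)=\lambda(\cS_{t_1-t}v_N(t))$ on $[0,t_1]$. As $h\downarrow0$, Lemma~\ref{lem:stab} gives
\[
|\Psi(t+h)-\Psi(t)|\le C\|v_N(t+h)-\cS_hv_N(t)\|_{H^{-1}}=Ch\|e_N(t)\|_{H^{-1}}+o(h).
\]
Hence $|\Psi(t_1)-\Psi(0)|\le C\|e_N\|_{L^1H^{-1}}$. Argue in the same way for $\tilde v_N$, and apply Lemma~\ref{lem:stab} once more to the initial values. We obtain
\[
|\lambda(v_N(t_1)-\tilde v_N(t_1))|\le C\big(\|e_N\|_{L^1H^{-1}}+\|\tilde e_N\|_{L^1H^{-1}}+\|v_N(0)-\tilde v_N(0)\|_{H^{-1}}\big),
\]
with $C$ independent of $N$. The right side tends to zero. So the holomorphic function $\Pi(u-\tilde u)(t_1)$ vanishes at $iy$ for all large $y$, and hence identically. Since $u$ and $\tilde u$ are real, $u(t_1)=\tilde u(t_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:non}]
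Let $u^\flat(t)=\cS_tu_0$ be the smooth solution. Put $\Phi_0=\frac1{20}\delta_0t^2\varpi$, so that $\dt\Phi_0=h$, and define
\[
u^{(0)}=u^\flat+\dx\Phi_0,\qquad R^{(0)}=\cL\Phi_0-2u^\flat\dx\Phi_0-(\dx\Phi_0)^2 .
\]
This pair solves \eqref{relaxed}. For $a\ge1$ we have $|\dx^a\varpi|+|\cH\dx^a\varpi|\lesssim\varpi$. Therefore, on $[0,1]$,
\[
R^{(0)}=h\,(1+O(t)),\qquad|\dx R^{(0)}|\lesssim h,\qquad|\dt R^{(0)}|\lesssim\delta_0,
\]
with constants depending only on $u_0$. Fix $T=T(u_0)\le1$ so that $h/2\le R^{(0)}\le2h$ on $[0,T]$. For all large $A$, the pair is admissible at level $0$ with $Z(t)=\{0\}$, and $R^{(0)}(T,0)\ge\delta_0/m_0$.

Proposition~\ref{prop:step} produces admissible pairs $(u^{(n)},R^{(n)})$ with $u^{(n)}(0)=u_0$ and
\[
\sup_t\|u^{(n+1)}-u^{(n)}\|_{H^{s_*}}\lesssim m_nN_{n+1}^{s_*}\sqrt{\delta_n}=m_n^{-1}.
\]
So $u^{(n)}$ converges in $C([0,T];H^{s_*})$ to some $u$, and $(u^{(n)})^2\to u^2$ in $C([0,T];L^1)$. By (A4), for every $M$,
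\[
\sup_t\int_{-M}^MR^{(n)}\,dx\lesssim m_n\delta_n\log(2+MN_n)\longrightarrow0 .
\]
Passing to the limit in \eqref{relaxed}, we find that $u$ solves \eqref{BO} on $[0,T]$.

The lower bound in Proposition~\ref{prop:step} at $n=0$, together with \eqref{vbound} and \eqref{sizes}, gives for large $A$
\[
\sup_t\|u-u^\flat\|_2\ge c\sqrt{\delta_0/m_0}-C\delta_0-C\sum_{n\ge1}m_n\sqrt{\delta_n}>0 .
\]
On the other hand, $\sup_t\|u-u^\flat\|_{H^{s_*}}\lesssim\delta_0+\sum_nm_n^{-1}$, which tends to zero as $A\to\infty$. Varying $A$ therefore gives infinitely many distinct solutions on $[0,T]$. Each of them can be continued to $\R$.
\end{proof}

\section{The periodic case}\label{sec:per}

On $\T$, frequency integrals become sums. Three parts of the argument need attention.

\subsection{The Strichartz estimates}
Van der Corput's second derivative test gives
\[
\Big|\sum_{0\le n\le2K}e^{i(nx-n^2t)}\Big|\lesssim K|t|^{\frac12}+|t|^{-\frac12}\lesssim|t|^{-\frac12},\qquad0<|t|\le K^{-1}.
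\]
So \eqref{str} follows from the usual $TT^*$ argument. The proof of \eqref{bil} is unchanged, because an interval of length $O(1)$ contains $O(1)$ integers. Lemma~\ref{lem:Y} and Section~\ref{sec:nf} then apply as written. No condition on the mean is needed, since both normal forms satisfy $\Omega\beta=\xi\mathfrak m$ also where $\Omega=0$.

\subsection{The stability estimate}
Normalize the measure of $\T$ to be one. For real $\varphi\in H^\infty(\T)$ and $k\ge0$, G\'erard's formula \cite[Theorem~3 and Remark~1]{Ger} reads, in our time direction,
\begin{equation}\label{explicitT}
\widehat{\cS_t\varphi}(k)=\langle\Pi\varphi,\mathcal V_\varphi^k1\rangle,\qquad\mathcal V_\varphi=e^{i(x+t)}e^{2itL_\varphi}.
\end{equation}

\begin{lemma}\label{lem:stabT}
If $\varphi_1,\varphi_2\in H^\infty(\T)$ are real, $\|\varphi_j\|_2\le B$, $k\ge0$ and $0\le t\le1$, then
\[
|\widehat{\cS_t\varphi_1}(k)-\widehat{\cS_t\varphi_2}(k)|\le C(B,k)\|\varphi_1-\varphi_2\|_{H^{-1}}.
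\]
\end{lemma}

\begin{proof}
Constants may depend on $B$. The operators $L_j=L_{\varphi_j}$ are self-adjoint with domain $H^1\cap L^2_+$, and $\|f\|_{H^1}\sim\|L_jf\|_2+\|f\|_2$ by the Gagliardo--Nirenberg inequality. So $\mathcal V_{\varphi_j}$ is an isometry of $L^2_+$ and is bounded in the $H^1$ norm. By \eqref{explicitT} and telescoping, it suffices to prove
\begin{equation}\label{groups}
\|(e^{i\tau L_1}-e^{i\tau L_2})f\|_2\lesssim\|\varphi_1-\varphi_2\|_{H^{-1}}\|f\|_{H^1},\qquad0\le\tau\le2.
\end{equation}

Take $g\in H^1\cap L^2_+$, and put $\alpha(\sigma)=e^{i\sigma L_1}f$ and $\beta(\sigma)=e^{i(\sigma-\tau)L_2}g$. Duhamel's formula gives
\[
\langle(e^{i\tau L_1}-e^{i\tau L_2})f,g\rangle=-i\int_\T(\varphi_1-\varphi_2)\,\Theta,\qquad\Theta=\int_0^\tau\alpha\bar\beta\,d\sigma .
\]
We have $\|\alpha(\sigma)\|_\infty\lesssim\|f\|_{H^1}$ and $\|\beta(\sigma)\|_2=\|g\|_2$. Integrating $\partial_\sigma\beta=\dx\beta-i\Pi(\varphi_2\beta)$ along characteristics gives, for intervals $I\subset[0,\tau]$,
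\[
\|\beta\|_{L^\infty_xL^2_I}\lesssim\|g\|_2+\|\varphi_2\beta\|_{L^1_IL^2_x}\lesssim\|g\|_2+|I|^{\frac12}\|\beta\|_{L^\infty_xL^2_I}.
\]
Absorbing the last term on short intervals, we get $\|\beta\|_{L^\infty_xL^2_{[0,\tau]}}\lesssim\|g\|_2$. Now
\[
\dx(\alpha\bar\beta)=\partial_\sigma(\alpha\bar\beta)+i\Pi(\varphi_1\alpha)\bar\beta-i\alpha\,\overline{\Pi(\varphi_2\beta)} .
\]
Integrating in $\sigma$, we obtain
\begin{align*}
\|\Theta\|_{H^1}&\lesssim\|\alpha\|_{L^\infty_{\sigma,x}}\big(\|g\|_2+\|\varphi_2\beta\|_{L^2_{\sigma,x}}\big)+\|\varphi_1\alpha\|_{L^2_{\sigma,x}}\|\beta\|_{L^\infty_xL^2_\sigma}\\
&\lesssim\|f\|_{H^1}\|g\|_2 .
\end{align*}
This proves \eqref{groups}.
\end{proof}

The proof of Theorem~\ref{thm:uniq} now applies with $\lambda(f)=\hat f(k)$, $k\ge0$, and with Lemma~\ref{lem:stabT} in place of Lemma~\ref{lem:stab}.

\subsection{The convex integration step}
In Section~\ref{sec:ci}, take
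\[
\varpi=1,\qquad r=m^{-2}\delta',
\]
and let $d_j$ be the largest element of $2\pi\cdot2^\Z$ that does not exceed $\min(2\pi,\delta/\lambda_j)$. Then \eqref{par} and \eqref{dj} still hold; for the latter, note that $\lambda_j\ge r=m\eps$. The lattices $\Gamma_j(t)$ are $2\pi$-periodic, and so is $e^{i\theta}$ because $K$ is an integer. The count \eqref{count} persists, since a lattice with $d_j=2\pi$ has a single point on $\T$.

Replace $\phi_\ell$ and $p_d$ by their periodizations, and let $|x|$ denote the distance to $0$ in $\T$. The multipliers $\cH\dx$ and $(1-\Pi)\dx^2$ commute with periodization, so the kernel bounds in Lemmas~\ref{lem:w} and~\ref{lem:z} follow from those on the line. The inequality $p_d*\nu\lesssim\nu$ is trivial, since $\nu$ no longer depends on $x$. In the verification of (A4), the third bound becomes $\min(R,r)\le m^{-2}\delta'$, which suffices because $\T$ is bounded. The rest of the proofs of Proposition~\ref{prop:step} and Theorem~\ref{thm:non} is unchanged, with initial pair $(u^\flat,h)$.

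\end{document}
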